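# The Li–Yau inequality with coefficient one on Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every step-two Carnot group of rank $n$, positive solutions of the heat equation satisfy Hamilton's matrix Harnack inequality $\nabla^2\log u\ge -Cn^2/t$, with $C$ absolute. Hence they satisfy the Li–Yau inequality in its original form, $|\nabla\log u|^2-\partial_t\log u\le N/2t$, with $N=O(n^3)$. Both orders in $n$ are optimal. On the Heisenberg group $\mathbb H^m$, $m\ge2$, the optimal constant is $N=2m+3$. In step three the inequality can fail for every $N$. On every Carnot group it holds if $\partial_t\log u$ is given any coefficient larger than one.

## 1. Introduction

Let $G$ be a Carnot group with identity $e$, and let $X_1,\dots,X_n$ be a left-invariant orthonormal basis of its first layer. We call $n$ the rank. Write $\nabla=(X_1,\dots,X_n)$ and $\Delta=\sum X_i^2$. Let $d$ be the Carnot–Carathéodory distance, $d(g)=d(e,g)$, $Q$ the homogeneous dimension, and $p_t$ the kernel of $P_t=e^{t\Delta}$.

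A *positive solution* is a smooth $u>0$ with $\partial_tu=\Delta u$ on $(0,T)\times G$. We say that $\mathrm{LY}(\delta,N)$ holds if every positive solution satisfies
$$|\nabla\log u|^2-\delta\,\partial_t\log u\le \frac N{2t}.$$

On Riemannian manifolds with nonnegative Ricci curvature, Li and Yau [LY] proved this with $\delta=1$ and $N$ the dimension. Hamilton [H] proved a matrix version under stronger curvature assumptions.

The value $\delta=1$ is special, because the inequality then reads $\Delta\log u\ge-N/2t$. This contains the Laplacian comparison theorem and gives the exact Gaussian exponent $d^2/4t$. Both consequences are lost when $\delta>1$.

### Previous results

Subelliptic Li–Yau inequalities go back to Cao and Yau [CY]. Bakry, Baudoin, Bonnefont and B. Qian [BBBQ] obtained $\delta>3$ on $\mathbb H^1$. Baudoin and Garofalo [BG] treated all step-two groups, with a coefficient $\delta>1$ depending on the group. Hu and Z. Qian [HQ] developed a change-of-measure approach to gradient estimates, under structural conditions on the brackets.

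The most general result is that of Baudoin and Yang [BY]: every Carnot group satisfies $\mathrm{LY}(\delta,N)$ for *some* $\delta,N$ depending on $Q$. They also show that $\delta$ may have to be large on other groups of polynomial growth.

For the distance, Juillet [J] proved that $\mathbb H^m$ has the measure contraction property with optimal exponent $2m+3$. Badreddine and Rifford [BR] proved measure contraction on step-two groups. Dragoni, Liu and Zhang [DLZ] proved that $d^2$ is horizontally semiconcave on such groups.

For the heat kernel, the general lower bound has exponent $d^2/((4-\varepsilon)t)$ [V]. Bounds with the exact exponent have been obtained for special groups by detailed asymptotic analysis; see [LMZ] and its references.

I know of no earlier proof of $\mathrm{LY}(1,N)$ on a nonabelian Carnot group.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $G$ have step two and rank $n$, let $u$ be a positive solution, and let $X,Y$ be unit vectors of the first layer. Then
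$$|[X,Y]\log u|\le\frac{\pi n}t,\qquad X^2\log u\ge-\frac{Cn^2}t .$$
In particular $\mathrm{LY}(1,2Cn^3)$ holds. On the free step-two group of rank $n$, $\mathrm{LY}(1,N)$ forces $N\ge n(n+1)(2n+1)/6$. Thus the orders $n^2$ and $n^3$ are optimal.

**Theorem 2.** On the Heisenberg group $\mathbb H^m$ of dimension $2m+1$, with $m\ge2$, every positive solution satisfies
$$|\nabla\log u|^2-\partial_t\log u\le\frac{2m+3}{2t},$$
and $2m+3$ is optimal. On $\mathbb H^1$ the optimal $N$ is finite and strictly larger than $5$.

We do not determine the optimal constant on $\mathbb H^1$.

**Theorem 3.** (a) On the Engel group, and on every free Carnot group of step at least three, $\mathrm{LY}(1,N)$ fails for all $N$.

(b) On every Carnot group and for every $\delta>1$, $\mathrm{LY}(\delta,N)$ holds for some $N$.

Only part (b) of Theorem 3 uses results of [BY].

**Corollary 4.** Let $G$ have step two, and let $N$ be as in Theorem 1 or 2. Then for $0<s<t$,
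$$u(s,g)\le u(t,g')\Big(\frac ts\Big)^{N/2}e^{d(g,g')^2/4(t-s)},$$
$$p_t(g)\ge e^{-1/4}\,p_t(e)\Big(2+\frac{d(g)^2}t\Big)^{-(N-Q)/2}e^{-d(g)^2/4t}.$$
Moreover $\Delta d^2\le 2N$ and $X^2d^2\le4Cn^2$ in the sense of distributions.

The proof of Theorem 1 uses the tilted Wiener measure $\mathbb Q$ of [HQ], but no Bochner formula. We bound $-X^2\log u$ by the $\mathbb Q$-mean cost of a control problem along the Brownian path. We then show that under $\mathbb Q$ the path, folded at its midpoint, solves a linear differential equation with bounded constant coefficients, up to an error of Brownian size. This holds uniformly in the base point and lets us construct a cheap control.

## 2. Preliminaries

**Reduction to the kernel.** Nonnegative solutions have the Widder representation [BU]
$$u(t+\tau,g)=\int u(\tau,g')\,p_t(g'^{-1}g)\,dg' .$$
Lipschitz and semiconvexity bounds for $\log u$ along the flow of a left-invariant field are preserved by left translations and by positive mixtures. For semiconvexity this is Hölder's inequality. The same is true of $\mathrm{LY}(\delta,N)$, which is equivalent to the linear inequalities
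$$2\langle a,\nabla u\rangle-|a|^2u\le\delta\,\partial_tu+\tfrac N{2t}u,\qquad a\in\mathbb R^n .$$
Letting $\tau\to0$ and using dilations, it therefore suffices to prove each estimate for $p_t$ at one time $t$.

We also use Varadhan's formula $-4t\log p_t\to d^2$ as $t\to0$. It holds locally uniformly by the Gaussian bounds in [V, VSC].

**Proof of Corollary 4.** Along a horizontal curve $\gamma$, $\mathrm{LY}(1,N)$ gives
$$\frac d{d\tau}\log u(\tau,\gamma_\tau)\ge-\frac N{2\tau}-\frac{|\dot\gamma|^2}4 .$$
Integrating along a geodesic gives the first inequality. Apply it to $p_s(e)=(t/s)^{Q/2}p_t(e)$ with $s=t/(2+d(g)^2/t)$ to get the second. The bounds on $d^2$ follow from Varadhan's formula. ∎

**The free group.** Every step-two group of rank $n$ is a quotient of
$$\mathbb F_n=\mathbb R^n\times\Lambda^2\mathbb R^n,\qquad (x,z)(x',z')=(x+x',\,z+z'+\tfrac12x\wedge x'),$$
by a homomorphism preserving the generators. Positive solutions lift, so it suffices to prove Theorem 1 on $\mathbb F_n$. Write $X_a$ for the horizontal field associated with $a\in\mathbb R^n$. Then $[X_a,X_b]=Z_{a\wedge b}$, the $z$-derivative in the direction $a\wedge b$.

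Let $w=(w^1,\dots,w^n)$ be a standard Brownian motion on $[0,2]$ under $\mathbb P$. Put
$$\mathcal A(w)=\tfrac12\int_0^2w\wedge dw,\qquad S(w)=(w_2,\mathcal A(w)).$$
Then $S(w)$ has density $p_1$, and $P_1F(g)=\mathbb E F(gS(w))$.

Integrals of $H^1$ functions against $dw$ are defined pathwise, by integration by parts. We define $\mathcal A$ as the limit of the areas of dyadic polygonal approximations. Then almost surely, simultaneously for all $h\in H^1([0,2];\mathbb R^n)$ with $h_0=0$,
$$\mathcal A(w+h)=\mathcal A(w)+\mathcal A(h)+\int_0^2h\wedge dw-\tfrac12h_2\wedge w_2 .\tag{1}$$

## 3. Proof of Theorem 1

In this section $n\ge2$, and $C$ denotes absolute constants. Matrix norms are operator norms.

### 3.1. The vertical estimate

**Lemma 5.** $|Z_{a\wedge b}\log p_1|\le\pi n|a||b|$.

*Proof.* By orthogonal invariance and antisymmetry, it suffices to show $(\partial_{z_{12}}+\pi n)p_1\ge0$.

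Identify the first coordinate plane with $\mathbb C$ and condition on $w^3,\dots,w^n$. The conditions $\int h\,dw^j=0$, $j\ge3$, are $n-2$ complex linear equations. We can therefore choose measurably a solution of the form
$$h_s=\sum_{k=1}^nc_k(e^{i\pi ks}-1),\qquad \int_0^2|\dot h|^2=2\pi^2\sum k^2|c_k|^2=1 .$$
Its signed area is $\sigma=\pi\sum k|c_k|^2\ge1/(2\pi n)$.

The paths $h$ and $ih$ are orthonormal in the Cameron–Martin space. Thus $w^1+iw^2=\gamma h+\tilde w$, where $\gamma$ is a standard Gaussian vector in $\mathbb R^2=\mathbb C$, independent of $\tilde w$.

Condition also on $\tilde w$. By (1), the only coordinate of $S(w)$ that depends on $\gamma$ is $z_{12}$, and
$$z_{12}=\sigma|\gamma+\gamma_0|^2+c$$
for constants $\gamma_0,c$. The density of $|\gamma+\gamma_0|^2$ is
$$\tfrac12e^{-(y+|\gamma_0|^2)/2}\,I_0(|\gamma_0|\sqrt y)\,1_{y>0},$$
where $I_0$ is the modified Bessel function. Its product with $e^{y/2}$ is nondecreasing.

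Since $1/(2\sigma)\le\pi n$, the conditional law $\nu$ of $S(w)$ satisfies $(\partial_{z_{12}}+\pi n)\nu\ge0$ as a distribution. Averaging proves the lemma. ∎

This proves the first estimate of Theorem 1.

### 3.2. A control problem

Fix $g\in\mathbb F_n$. Put $F=p_1(g\,\cdot)$ and define the probability measure
$$d\mathbb Q=\frac{F(S(w))}{p_2(g)}\,d\mathbb P .$$
Let
$$K(w)=\inf\Big\{\int_0^2\dot\phi^2:\ \phi\in H^1(0,2),\ \phi(0)=1,\ \phi(2)=0,\ \int_0^2\phi\,dw=0\Big\}.$$

**Lemma 6.** If $|a|=1$, then $X_a^2\log p_2(g)\ge-\mathbb E_{\mathbb Q}K$.

*Proof.* Choose coordinates so that $a=e_1$. Let $\phi$ be the minimizer when only the constraints $\int\phi\,dw^j=0$ with $j\ge2$ are kept, together with the boundary conditions. It exists because $1,w^2,\dots,w^n$ are almost surely linearly independent. It depends only on $w^2,\dots,w^n$, and $\int\dot\phi^2\le K$.

By (1),
$$S\big(w+\tau(1-\phi)e_1\big)=(\tau e_1,0)\,S(w).$$
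The Cameron–Martin theorem for $w^1$, with the other coordinates fixed, gives
$$R(\tau):=\frac{p_2(g\cdot(\tau e_1,0))}{p_2(g)}=\mathbb E_{\mathbb Q}\exp\Big(-\tau\int\dot\phi\,dw^1-\frac{\tau^2}2\int\dot\phi^2\Big).$$
By Cauchy–Schwarz and Jensen,
$$R(\tau)R(-\tau)\ge\big(\mathbb E_{\mathbb Q}e^{-\tau^2K/2}\big)^2\ge e^{-\tau^2\mathbb E_{\mathbb Q}K}.$$
Take logarithms, divide by $\tau^2$, and let $\tau\to0$. ∎

It remains to prove $\mathbb E_{\mathbb Q}K\le Cn^2$, uniformly in $g$.

### 3.3. Folding the path

For $0\le s\le1$ put
$$w'_s=w_2-w_{2-s},\qquad \alpha=\frac{w-w'}{\sqrt2},\qquad\beta=\frac{w+w'}{\sqrt2}.$$
Under $\mathbb P$, $\alpha$ and $\beta$ are independent standard Brownian motions on $[0,1]$. Splitting the area at time $1$ gives
$$\mathcal A(w)=\tfrac12\int_0^1w\wedge dw-\tfrac12\int_0^1w'\wedge dw'+\tfrac12w_1\wedge w_1' .$$
Hence
$$w_2=\sqrt2\,\beta_1,\qquad\mathcal A(w)=\int_0^1\alpha\wedge d\beta=\int_0^1d\alpha_s\wedge(\beta_1-\beta_s).\tag{2}$$
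The area is now linear in each of $\alpha$ and $\beta$.

Let $\xi=(\alpha,\beta)$, a path in $\mathbb R^{2n}$. Define
$$\|W\|_*^2=\int_0^1e^{-4\pi ns}|W_s|^2ds,\qquad D=\inf_{\|M\|\le\pi n,\ c\in\mathbb R^{2n}}\Big\|\xi_s-cs-M\int_0^s\xi_r\,dr\Big\|_* ,$$
where $M$ ranges over real $2n\times2n$ matrices.

**Lemma 7.** $\mathbb E_{\mathbb Q}D^4\le C/n^2$.

*Proof.* We use a consequence of Föllmer's construction [F].

> Let $U$ be a smooth function on a Euclidean space, with $\nabla U$ taking values in a compact convex set $\mathcal C$. Then the standard Gaussian measure tilted by $e^U$ is the law of $\Gamma+\kappa$, where $\Gamma$ is standard Gaussian and $\kappa\in\mathcal C$ almost surely.

To see this, tilt the law of a Brownian motion $b$ by $e^{U(b_1)}$. By Girsanov's theorem, $b$ acquires the drift $T_{1-t}(e^U\nabla U)/T_{1-t}(e^U)$, where $T_t$ is the Brownian semigroup. This drift lies in $\mathcal C$, and so does its integral over $[0,1]$.

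By Lemma 5, at every point $Z_{a\wedge b}\log F=\langle a,\Omega b\rangle$ for a skew matrix $\Omega$ with $\|\Omega\|\le\pi n$.

Condition on $\beta$. By (2), $\log F(S(w))$ depends only on the projection of $\alpha$ onto the finite-dimensional Cameron–Martin subspace
$$\Big\{\int_0^\cdot\Omega(\beta_1-\beta_r)\,dr:\ \Omega\text{ skew}\Big\}.$$
Its gradient lies in the compact convex subset given by $\|\Omega\|\le\pi n$. Apply the statement above to this projection, leaving the independent complementary part unchanged. The conditional $\mathbb Q$-law of $\alpha$ is then the law of
$$B_s+\Omega_1\int_0^s(\beta_1-\beta_r)\,dr,$$
where $B$ is a Brownian motion and $\Omega_1$ is random with $\|\Omega_1\|\le\pi n$. Therefore
$$D_1:=\inf_{\|\Omega\|\le\pi n,\ c}\Big\|\alpha_s-cs+\Omega\int_0^s\beta\Big\|_*\quad\text{satisfies}\quad\mathbb E_{\mathbb Q}D_1^4\le\mathbb E\|B\|_*^4 .$$

Next condition on $(\alpha,\beta_1)$, and apply the same argument to the bridge $\beta_s-s\beta_1$. Its conditional $\mathbb Q$-law is that of
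$$B'_s-\Omega_2\int_0^s(\alpha_r-\bar\alpha)\,dr,$$
where $B'$ is a Brownian bridge, $\|\Omega_2\|\le\pi n$ and $\bar\alpha=\int_0^1\alpha$. Define $D_2$ like $D_1$, with $\alpha$ and $\beta$ exchanged. Then $\mathbb E_{\mathbb Q}D_2^4\le\mathbb E\|B'\|_*^4$.

Taking $M$ block off-diagonal shows that $D^2\le D_1^2+D_2^2$. Both $\mathbb E|B_s|^4$ and $\mathbb E|B'_s|^4$ are at most $3n^2s^2$. By Minkowski's inequality, $\mathbb E\|B\|_*^4$ and $\mathbb E\|B'\|_*^4$ are at most
$$3\Big(\int_0^\infty ns\,e^{-4\pi ns}ds\Big)^2\le \frac C{n^2}.\qquad∎$$

### 3.4. An approximate control

The next lemma is deterministic.

**Lemma 8.** Let $M$ be a real $2n\times2n$ matrix with $\|M\|\le\pi n$. There is a real $k\in L^2(0,1)$ with $\int k=1$ and $\int k^2\le Cn^2$ such that
$$\Big|\int_0^1k(s)\,\xi_s\,ds\Big|\le Cn\|W\|_*$$
whenever continuous paths $\xi,W$ satisfy $\xi_s=W_s+cs+M\int_0^s\xi$ for some vector $c$.

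*Proof.* Write $\hat k(\zeta)=\int_0^\infty k(s)e^{\zeta s}ds$.

*Step 1: a single factor.* Fix a smooth $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $T>0$ let
$$\mu(s)=-\frac d{ds}\big(e^{-s}\chi(s-T)\big),\qquad s\ge0 .$$
Then $\mu$ is supported in $[0,T+1]$ and $\int\mu=1$.

We have $\mu(s)=e^{-s}-e^{-T}\rho(s-T)$, where $\rho$ is a fixed smooth function that vanishes for $s\le0$ and equals $e^{-s}$ for $s\ge1$. On the strip $|\operatorname{Re}\zeta|\le\frac14$, two integrations by parts give
$$\Big|\hat\mu(\zeta)-\frac1{1-\zeta}\Big|\le\frac{Ce^{-3T/4}}{|1-\zeta|^2}.$$
On the same strip,
$$\Big|1-\frac1{1-\zeta}\Big|=\Big(1-\frac{1-2\operatorname{Re}\zeta}{|1-\zeta|^2}\Big)^{1/2}\le1-\frac1{4|1-\zeta|^2}.$$
Fix $T$ to be a sufficiently large absolute constant. The entire function $\theta=1-\hat\mu$ then satisfies $\theta(0)=0$ and
$$|\theta(\zeta)|\le1,\qquad|1-\theta(\zeta)|\le \frac C{|1-\zeta|}\qquad\text{for }|\operatorname{Re}\zeta|\le\tfrac14 .\tag{3}$$

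*Step 2: the function $k$.* Let $\lambda_1,\dots,\lambda_{2n}$ be the eigenvalues of $M$, with multiplicity, and let $\lambda_0=0$. Put $L=\max\{12\pi n,(2n+1)(T+1)\}$ and
$$\Theta(\zeta)=\prod_{j=0}^{2n}\theta\Big(\frac{\zeta-\lambda_j}L\Big).$$
This is the transform of the convolution of the measures $\delta_0-Le^{-\lambda_js}\mu(Ls)\,ds$. Hence $\Theta=1-\hat k$, with $k$ bounded and supported in $[0,1]$. The function $k$ is real because the nonreal eigenvalues occur in conjugate pairs.

The entire function $\Theta$ is divisible by $\zeta\det(\zeta-M)$. By Cayley–Hamilton, both $\Theta(\zeta)$ and $\Theta(\zeta)/\zeta$ vanish at $M$. Thus
$$\int k=1,\qquad\hat k(M)=I,\qquad\int_0^1k(s)\int_0^se^{rM}dr\,ds=0 .\tag{4}$$

On the line $\zeta=2\pi n+iy$, the bounds (3) apply to every factor. They give $|\Theta|\le1$ and
$$|\hat k|\le\min\Big\{2,\ \sum_j\frac{CL}{|L-\zeta+\lambda_j|}\Big\}\le\min\Big\{2,\frac{Cn^2}{|y|}\Big\}.$$
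So $\int|\hat k(2\pi n+iy)|^2dy\le Cn^2$. Plancherel's theorem gives $\int k^2\le Cn^2$.

*Step 3: the error.* Solving the equation for $\xi$,
$$\xi_s=W_s+\int_0^sMe^{(s-r)M}W_r\,dr+\int_0^se^{rM}c\,dr .$$
By (4), the term containing $c$ disappears on integration against $k$. Hence
$$\int_0^1k\,\xi=\int_0^1\mathcal K(r)W_r\,dr,\qquad\mathcal K(r)=k(r)I+\int_r^1k(s)Me^{(s-r)M}ds .$$
Extend $\mathcal K$ by zero for $r>1$. Using $\hat k(M)=I$, we compute
$$\hat{\mathcal K}(\zeta)=\hat k(\zeta)I-\Theta(\zeta)\,M(\zeta-M)^{-1}.$$
On $\operatorname{Re}\zeta=2\pi n$ we have $\|M(\zeta-M)^{-1}\|\le2\pi n/|\zeta|$. Therefore $\int\|\hat{\mathcal K}(2\pi n+iy)\|^2dy\le Cn^2$.

For each unit vector $v$, Plancherel's theorem gives $\int e^{4\pi nr}|\mathcal K(r)^Tv|^2dr\le Cn^2$. Cauchy–Schwarz finishes the proof. ∎

### 3.5. Correcting the error

Let $\bar w=\frac12\int_0^2w$ and $\Sigma=\int_0^2(w_s-\bar w)(w_s-\bar w)^Tds$.

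**Lemma 9.** $\mathbb E_{\mathbb Q}\|\Sigma^{-1}\|^2\le Cn^2$.

*Proof.* Given $\beta$, choose measurably $L^2(0,1)$-orthonormal functions $f_1,\dots,f_{5n}$ in the span of $\{\sin\pi ls:1\le l\le7n\}$, each satisfying the $2n$ linear conditions
$$\int_0^1f_j(s)(\beta_1-\beta_s)\,ds=0,\qquad\int_0^1f_j\,d\beta=0 .$$
Put $Y_j=\int_0^1f_j\,d\alpha\in\mathbb R^n$. Under $\mathbb P$ these are independent standard Gaussian vectors. By (2) and the first condition, they are independent of $(\beta,S(w))$. So they have the same law under $\mathbb Q$.

By the second condition,
$$Y_j=\sqrt2\int_0^1f_j\,dw=-\sqrt2\int_0^1\dot f_j\,(w-\bar w)\,ds .$$
Every $f$ in the span of the $f_j$ satisfies $\|\dot f\|_2\le7\pi n\|f\|_2$. It follows that
$$\mathcal W:=\sum_jY_jY_j^T\le2(7\pi n)^2\,\Sigma .$$

The standard bound for the least singular value of an $n\times5n$ Gaussian matrix [HMT, Proposition A.3] gives
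$$\Pr\big(\lambda_{\min}(\mathcal W)\le\varepsilon^2n\big)\le(2\varepsilon)^{4n+1}\qquad(\varepsilon>0).$$
Hence $\mathbb E\|\mathcal W^{-1}\|^2\le C/n^2$, and the lemma follows. ∎

**End of the proof of the matrix inequality.** Fix a path, and fix $M,c$ as in the definition of $D$. Let $W_s=\xi_s-cs-M\int_0^s\xi$. Take $k$ from Lemma 8, extended by zero, and put $\phi(s)=\int_s^2k$. Then $\phi(0)=1$ and $\phi(2)=0$. Since $w=(\alpha+\beta)/\sqrt2$ on $[0,1]$,
$$v:=\int_0^2\phi\,dw=\int_0^1k\,w\,ds\quad\text{satisfies}\quad|v|\le Cn\|W\|_* .$$

Define $\psi(s)=\int_0^s\langle\Sigma^{-1}v,w_r-\bar w\rangle\,dr$. Then
$$\psi(0)=\psi(2)=0,\qquad\int\psi\,dw=-v,\qquad\int\dot\psi^2=\langle v,\Sigma^{-1}v\rangle .$$
So $\phi+\psi$ is admissible for $K$. Taking the infimum over $M$ and $c$,
$$K\le Cn^2\big(1+\|\Sigma^{-1}\|D^2\big).$$
Lemmas 7 and 9 and Cauchy–Schwarz give $\mathbb E_{\mathbb Q}K\le Cn^2$. Lemma 6 and Section 2 now give $X^2\log u\ge-Cn^2/t$.

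Summing over an orthonormal basis gives $\mathrm{LY}(1,2Cn^3)$, because $\Delta\log u=\partial_t\log u-|\nabla\log u|^2$.

### 3.6. Optimality of the orders

By Varadhan's formula, $\mathrm{LY}(1,N)$ implies $\frac12\Delta d^2\le N$ wherever $d^2$ is smooth.

We use the following result of Agrachev, Barilari and Rizzi [ABR]. Let $\gamma$ be an ample equiregular geodesic from $e$ whose geodesic flag has dimension increments $d_1,d_2,\dots$. Then $d^2(\cdot,\gamma(t))$ is smooth near $e$ for small $t>0$, and
$$\tfrac12\Delta d^2(\cdot,\gamma(t))(e)\longrightarrow\sum_i(2i-1)d_i\qquad(t\to0).$$

On $\mathbb F_n$, take the geodesic with horizontal velocity $v(t)=e^{tJ}v_0$, where $J$ is skew with simple spectrum and $v_0$ is a cyclic vector. Its flag is
$$\mathcal F^i=\mathbb R^n\oplus\big(\mathbb R^n\wedge\operatorname{span}(v,Jv,\dots,J^{i-2}v)\big).$$
So it is ample and equiregular, with $d_i=n-i+1$ for $1\le i\le n$. Therefore
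$$N\ge\sum_{i=1}^n(2i-1)(n-i+1)=\frac{n(n+1)(2n+1)}6 .$$
This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

Use coordinates $(x,z)\in\mathbb R^{2m}\times\mathbb R$ with $[X_j,X_{m+j}]=\partial_z$, and put $s=|x|^2/4$. Let $\nabla_0$ and $\Delta_0$ be the Euclidean gradient and Laplacian in $\zeta=(s,z)$. On functions of $(s,z)$,
$$\Delta=s\Delta_0+m\partial_s,\qquad|\nabla f|^2=s|\nabla_0f|^2 .$$
The heat kernel [G] is $p_t=c\,t^{-m-1}e^{-s/t}\,r(s/t,z/t)$, where
$$r(s,z)=\int_{\mathbb R}\Big(\frac\lambda{\sinh\lambda}\Big)^me^{-s\varphi(\lambda)+i\lambda z}d\lambda,\qquad\varphi(\lambda)=\lambda\coth\lambda-1=\sum_{k\ge1}\frac{2\lambda^2}{\lambda^2+\pi^2k^2}.$$
Put
$$f=\log p_1,\qquad P=\nabla_0f,\qquad y=1+f_s=\partial_s\log r,\qquad H=s|P|^2+\zeta\cdot P .$$
At $t=1$, scaling gives
$$|\nabla\log p|^2-\partial_t\log p=m+1+H .$$
So we must prove $H\le\frac12$. The heat equation reads
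$$\tau:=-s\Delta_0f=H+1+my .\tag{5}$$

We treat the region $y<0$ directly, and the remaining region by a maximum principle. In Sections 4.1 and 4.2 we assume $m\ge2$.

### 4.1. The region $y<0$

Let $\langle\cdot\rangle$ denote the mean for the probability density on $(0,\infty)$ proportional to $(\lambda/\sinh\lambda)^me^{-s\varphi}$. Put $\kappa_0=-f_{zz}(s,0)=\langle\lambda^2\rangle$.

**Lemma 10.** $2s+\frac45\le3/\kappa_0$.

*Proof.* The density has logarithmic derivative $-m\varphi/\lambda-s\varphi'$. Integrate by parts against $2\lambda^2/(3\varphi')$. Since $m\ge2$, this gives
$$\tfrac23s\kappa_0\le\langle AJ\rangle,\qquad A=\frac{2\lambda}{3\varphi'},\qquad J=2-\frac{\lambda\varphi''}{\varphi'}-2\varphi .$$
With $v=\lambda^2$, it suffices to prove $AJ\le1-\frac4{15}v$.

Let $V$ take the value $(\pi k)^{-2}$ with probability $6(\pi k)^{-2}$, for $k\ge1$. Then $\mathbb EV=1/15$, and
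$$\varphi=\frac v3\,\mathbb E(1+vV)^{-1},\qquad\frac1A=\mathbb E(1+vV)^{-2},\qquad\frac{\lambda\varphi''}{\varphi'}=1-4A\,\mathbb E\frac{vV}{(1+vV)^3}.$$
Jensen's inequality gives $1\le A\le(1+v/15)^2$ and $\varphi\ge5v/(15+v)$. Chebyshev's covariance inequality, followed by Jensen, gives
$$A\,\mathbb E\frac{vV}{(1+vV)^3}\le\mathbb E\frac{vV}{1+vV}\le\frac v{15+v}.$$
Hence
$$J\le1-\frac{6v}{15+v}=\frac{1-v/3}{1+v/15}.$$

There are three cases.

- If $v\le3$, then $AJ\le(1+v/15)(1-v/3)\le1-4v/15$.
- If $3\le v\le15/2$, then $J\le0$, so $AJ\le J\le1-4v/15$.
- If $v\ge15/2$, use $\varphi''=2\varphi/\sinh^2\lambda\ge0$, $\varphi'\le1$ and $\varphi\ge\lambda-1$. They give $J\le4-2\lambda<0$ and $A\ge2\lambda/3$. Since $\lambda\ge5/2$, we get $AJ\le\frac83\lambda-\frac43\lambda^2\le-\frac4{15}v$. ∎

**Lemma 11.** If $y<0$ at a point, then $H\le\frac12$ there. Also $H\le0$ on $\{s=0\}$.

*Proof.* The function $(\lambda/\sinh\lambda)^me^{-s\varphi}$ is completely monotone in $\lambda^2$, by the product formula for $\sinh$ and the series for $\varphi$. It vanishes at infinity. By Bernstein's theorem, $r(s,\cdot)$ is a mixture of centered Gaussians. So $\log r$ is a decreasing convex function of $z^2$. In particular $H(0,z)=zf_z\le0$.

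Write $b=f_z=-\kappa z$, with $\kappa=\kappa_0$ at $z=0$. Convexity gives
$$0<\kappa\le\kappa_0,\qquad\frac{r(s,z+h)}{r(s,z)}\ge e^{bh-\kappa h^2/2}.$$

Let $\Pi(dh)=\sum_{k\ge1}\pi ke^{-\pi k|h|}dh$. Then $\varphi(\lambda)=\int(1-\cos\lambda h)\,\Pi(dh)$, so
$$\partial_sr=\int\Big(\frac{r(s,z+h)+r(s,z-h)}2-r(s,z)\Big)\Pi(dh).$$
Put $\eta=-y$ and $\Phi(\kappa)=\int(1-e^{-\kappa h^2/2})\,\Pi(dh)$. It follows that
$$\eta\le\int\big(1-e^{-\kappa h^2/2}\cosh bh\big)\Pi(dh)\le\Phi(\kappa)-b^2\Phi'(\kappa).$$

If $\eta>0$, then $\vartheta:=b^2\Phi'/\Phi$ lies in $[0,1)$ and $\eta\le(1-\vartheta)\Phi$. Therefore
$$H=s\eta(1+\eta)+b^2\Big(s-\frac1\kappa\Big)\le(1-\vartheta)\,s\Phi(1+\Phi)+\vartheta\Big(s-\frac1\kappa\Big)\frac\Phi{\Phi'} .\tag{6}$$
We show that both terms of this convex combination are at most $\frac12$.

The second, fourth and sixth moments of $\Pi$ are $\frac23$, $\frac8{15}$ and $\frac{32}{21}$. Taylor's formula and Jensen's inequality give
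$$\Phi\le\frac\kappa3,\qquad\Phi\le\frac\kappa3\Big(1-\frac\kappa5+\frac{2\kappa^2}{21}\Big),\qquad\Phi'\ge\frac13e^{-2\kappa/5}.$$
Lemma 10 gives $0\le2s\le\frac3\kappa(1-\frac4{15}\kappa)$. Hence
$$\Big(s-\frac1\kappa\Big)\frac\Phi{\Phi'}\le\frac12\Big(1-\frac45\kappa\Big)_+e^{2\kappa/5}\le\frac12,$$
and
$$2s\Phi(1+\Phi)\le\frac{3\Phi}\kappa\Big(1+\frac\kappa{15}-\frac{4\kappa^2}{45}\Big).$$
For $\kappa\ge1$, both factors on the right are at most $1$. For $\kappa\le1$, their product is at most $(1-\kappa/10)(1+\kappa/15)\le1$. Now (6) gives $H\le\frac12$. ∎

### 4.2. The maximum principle

Put $B=2sP+\zeta$ and $\mathcal L=s\Delta_0+B\cdot\nabla_0+m\partial_s$.

**Lemma 12.** Where $s>0$ and $H\ge0$,
$$\mathcal LH+2|\nabla_0H|\ge3\big(H-\tfrac12\big)+(2m+3)y .$$

*Proof.* Let $E=\nabla_0^2f$ and $e_1=(1,0)$. Direct differentiation gives
$$\nabla_0H=EB+|P|^2e_1+P,$$
$$\Delta_0H=B\cdot\nabla_0\Delta_0f+2s|E|^2+4(EP)_1+2\Delta_0f ,$$
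where $|E|$ is the Hilbert–Schmidt norm. Differentiating (5) along $B$ and using the first identity,
$$sB\cdot\nabla_0\Delta_0f=-B\cdot\nabla_0H-mH_s+m(|P|^2+f_s)+\tau(2f_s+1).$$

Identify $\mathbb R^2$ with $\mathbb C$. Since $2sE$ is symmetric with trace $-2\tau$, there is $\sigma\in\mathbb C$ such that $2sEv=-\tau v+\sigma\bar v$ for all $v$. Then
$$2s^2|E|^2=\tau^2+|\sigma|^2,\qquad4s(EP)_1=-2\tau f_s+2\operatorname{Re}(\sigma\bar P).$$
Substituting, we obtain
$$\mathcal LH=(m-1)|P|^2+mf_s+\tau^2-\tau+|\sigma+P|^2,\tag{7}$$
$$2s\nabla_0H=(\sigma+P)\bar B-\tau B+P\zeta ,\tag{8}$$
where the products in (8) are complex products.

We have $|B|^2=|\zeta|^2+4sH$, so $|B|\ge|\zeta|\ge s$. By (8),
$$|\sigma+P|^2\ge|\sigma+P|-\tfrac14\ge\tau-|P|-2|\nabla_0H|-\tfrac14 .$$
Insert this into (7) and use $|P|\le(1+|P|^2)/2$:
$$\mathcal LH+2|\nabla_0H|\ge\big(m-\tfrac32\big)|P|^2+m(y-1)+\tau^2-\tfrac34 .$$
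Finally use $m\ge2$, $|P|^2\ge(y-1)^2\ge1-2y$, $\tau^2\ge3\tau-\frac94$, and (5). ∎

By Theorem 1, $H^*=\sup H$ is finite. Suppose $H^*>\frac12$.

For $\varepsilon>0$, the function $H-\varepsilon\log|1+\zeta|$ attains its maximum over $\{s\ge0\}$ at some point $\zeta_\varepsilon$, and $H(\zeta_\varepsilon)\to H^*$ as $\varepsilon\to0$. For small $\varepsilon$, Lemma 11 shows that $s>0$ and $y\ge0$ at $\zeta_\varepsilon$.

The function $\log|1+\zeta|$ is harmonic. So at $\zeta_\varepsilon$,
$$\Delta_0H\le0,\qquad|\nabla_0H|=\frac{\varepsilon}{|1+\zeta|},\qquad|B|\le|\zeta|+2H^* .$$
Lemma 12 then gives $3(H(\zeta_\varepsilon)-\frac12)\le(m+3+2H^*)\varepsilon$. Letting $\varepsilon\to0$ contradicts $H^*>\frac12$. Thus $H\le\frac12$.

### 4.3. Sharpness

Now let $m\ge1$. At $z=0$ we have $H=s\eta(1+\eta)$ with $\eta=\langle\varphi\rangle$. Near zero, $\lambda^2=3\varphi+\frac35\varphi^2+O(\varphi^3)$. Hence
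$$\Big(\frac\lambda{\sinh\lambda}\Big)^md\lambda=c\,\varphi^{-1/2}\Big(1-\Big(\frac m2-\frac3{10}\Big)\varphi+O(\varphi^2)\Big)d\varphi .$$
Watson's lemma gives, as $s\to\infty$,
$$\eta=\frac1{2s}-\Big(\frac m2-\frac3{10}\Big)\frac1{2s^2}+O(s^{-3}),\qquad H(s,0)=\frac12+\frac{8-5m}{20s}+O(s^{-2}).$$
So $2m+3$ cannot be lowered. For $m=1$, $H(s,0)>\frac12$ when $s$ is large, so the optimal $N$ exceeds $5$. It is finite by Theorem 1. ∎

## 5. Proof of Theorem 3

### (a) Failure of coefficient one

The obstruction is Martinet's abnormal geodesic, which is also known to obstruct measure contraction [BoR].

The Engel group is $\mathbb R^4$, with coordinates $(x,y,v,z)$ and generators
$$X_1=\partial_x,\qquad X_2=\partial_y+x\partial_v+x^2\partial_z .$$
Its positive solutions lift to every free Carnot group of step at least three. So it suffices to treat the Engel group.

Consider a horizontal curve of length $\ell$ from the origin to a point with $y\ge0$. Let $b=\int(\dot y)_-$ and $\rho=\max|x|$ along the curve. Then $z\ge-\rho^2b$, and
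$$\ell^2\ge(y+2b)^2+\rho^2\ge y^2+4\rho\sqrt{yb}.$$
Since always $d\ge|y|$, it follows that at every point
$$d^2\ge y^2+4\sqrt{y_+z_-}.\tag{9}$$

Suppose $\mathrm{LY}(1,N)$ holds. Then $V_t=-4t\log p_t$ satisfies $\Delta V_t\le2N$, and it is bounded below uniformly for $t\le1$. Itô's formula and Fatou's lemma give $P_hV_t\le V_t+2Nh$. Letting $t\to0$ and using Fatou again,
$$P_hd^2\le d^2+2Nh .$$

Apply this at $(0,1,0,0)$, where $d=1$, with $h=\varepsilon^2$. The diffusion started there has, at time $\varepsilon^2$, coordinates $y=1+\varepsilon Y$ and $z=\varepsilon^3Z$. The law of $(Y,Z)$ does not depend on $\varepsilon$, $\mathbb EY=0$, and $\Pr(Z<0)>0$. By (9),
$$1+4\varepsilon^{3/2}\,\mathbb E\sqrt{(1+\varepsilon Y)_+Z_-}\le1+2N\varepsilon^2 .$$
This is false for small $\varepsilon$. ∎

### (b) Every coefficient larger than one

Baudoin and Yang [BY, §1.6, Lemma 4.5 and Corollary 4.6] proved that on every Carnot group there are $c_0,C_0>0$ such that
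$$|\nabla\log p_t|\le C_0\Big(\frac1{\sqrt t}+\frac dt\Big),\qquad t\,\partial_t\log p_t\ge c_0\frac{d^2}t-C_0 .\tag{10}$$

Let $\mathcal U$ be the class of smooth positive solutions on $(-\infty,0]\times G$ with $|\nabla\log u|\le C_0$ and $\partial_tu\ge0$. On the backward unit cylinder at any point, such a solution is bounded by a fixed multiple of its value at that point. Interior estimates therefore give uniform bounds for all time and left-invariant derivatives of $\log u$ of order at least one. Hence $\{u\in\mathcal U:u(0,e)=1\}$ is compact in $C^\infty_{\rm loc}$.

*Claim: every $u\in\mathcal U$ satisfies $|\nabla\log u|^2\le\partial_t\log u$.*

We adapt Margulis's argument for harmonic functions [M]. Suppose $G$ has step $r\ge2$, and let $Z$ lie in the top layer. Let $\gamma$ be the maximum of $Z\log u(0,e)$ over $\mathcal U$, attained at $u_*$.

The class $\mathcal U$ is invariant under left translations and backward time shifts, and $Z$ is central. So $\gamma u_*-Zu_*$ is a nonnegative solution vanishing at $(0,e)$. By the strong maximum principle it vanishes identically. Consequently, for all $k>0$,
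$$|\gamma|k=\Big|\log\frac{u_*(0,\exp kZ)}{u_*(0,e)}\Big|\le C_0\,k^{1/r}d(\exp Z).$$
This forces $\gamma=0$. Applying this to $\pm Z$ shows that every $u\in\mathcal U$ descends to the quotient of $G$ by its top layer.

By induction on the step, $u$ descends to a positive ancient solution on $\mathbb R^n$. The Euclidean Li–Yau inequality, with initial time tending to $-\infty$, proves the claim.

Now fix $\delta>1$, and suppose that $|\nabla\log p_t|^2-\delta\,\partial_t\log p_t$ tends to $+\infty$ along a sequence $(1,g_j)$. Then $\rho_j=1/d(g_j)\to0$. With $D_\rho$ the dilations of $G$, put
$$u_j(t,g)=\frac{p_{1+\rho_j^2t}(g_j\,D_{\rho_j}g)}{p_1(g_j)} .$$
By (10), locally uniformly,
$$|\nabla\log u_j|\le C_0+o(1),\qquad\partial_t\log u_j\ge c_0-o(1).$$
By the same interior estimates, a subsequence converges in $C^\infty_{\rm loc}((-\infty,0]\times G)$ to some $u\in\mathcal U$. At $(0,e)$ this limit satisfies $\partial_t\log u\ge c_0>0$ and $|\nabla\log u|^2\ge\delta\,\partial_t\log u$. This contradicts the claim.

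So the kernel inequality holds at $t=1$ for some $N$, and Section 2 gives $\mathrm{LY}(\delta,N)$. ∎
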